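# On the Distribution of the Local Fields at the End of the Zero Temperature Dynamics of the SK Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Parisi found numerically that the zero temperature dynamics of the Sherrington–Kirkpatrick model ends in configurations whose density of local fields vanishes linearly at the origin. We prove the integrated form of this law, up to logarithms, for the sequential and the greedy algorithm with Gaussian couplings. The fraction of fields smaller than $x$ lies between $cx^2/\ln^2(1/x)$ and $Cx^2\ln(1/x)$. The algorithms are followed until they stop, with a threshold for a flip that may vanish almost as fast as $1/N$. At zero threshold the result covers the runs with $o(N^2/\ln N)$ flips.

## 1 Introduction

Parisi [1] studied numerically the configurations in which single spin descent stops in the SK model. He reported two unexpected properties: a weak breaking of replica symmetry, and a density $P(h)$ of local fields that vanishes linearly at $h=0$. This note concerns the second.

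For the ground state such a pseudogap is explained by stability against flipping many spins [2]. Stability against one flip does not imply it, and the count of the one-flip stable states gives $P(0)>0$ [1,3]. The linear law has since been confirmed on larger systems [4] and explained by approximate kinetic equations and marginality arguments [3,5,6].

The rigorous results do not reach the end of the dynamics. Dandi, Gamarnik, Pernice and Zdeborová [7] solve a block version of the sequential algorithm for a fixed number of sweeps. The closest work is by Huang and Sellke [8], who prove that Lipschitz and low degree algorithms do not find states with a gap in $P(h)$. There are related results for the perceptron [9]. The sequential and greedy algorithms, run to the end, are not known to belong to these classes.

We shall prove that the fraction $F(x)$ of final fields smaller than $x$ obeys

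$$c\,\frac{x^2}{\ln^2(1/x)}\le F(x)\le C\,x^2\ln(1/x). \tag{1}$$

This fixes the exponent of the pseudogap. The precise hypotheses are in Section 3.

The difficulty is that the change of the fields after one flip reveals a whole column of couplings. If we condition on the fields seen during a long run, no randomness is left. We condition instead on the list of flipped spins. The couplings compatible with a list form a convex set, and this is almost the only property of the dynamics that we use. Convex partitions of this kind were used for other problems by Rademacher and Vempala [10].

Section 2 contains general results on Gaussian matrices confined to a convex set. Section 3 defines the algorithms and states the theorem, Section 4 proves it, and Section 5 draws some conclusions.

## 2 Gaussian couplings in a convex set

Let $G$ be a symmetric $N\times N$ matrix with independent centred Gaussian entries, of variance $1/N$ off the diagonal and $2/N$ on it. Its law is $\gamma$. We write $\|G\|$ for the operator norm, while *distances* between matrices are in the Frobenius norm.

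We fix $x\le x_0$, where $x_0$ is a sufficiently small absolute constant, and put $\ell=\ln(1/x)$. We assume $x^{20}N\ge\ln N\ge1$, so that fixed powers of $N$ are negligible compared with $e^{x^{10}N}$. The letters $c,C$ denote positive absolute constants.

### 2.1 The soluble case of linear constraints

Let $P$ be the projector on a subspace $V\subset\mathbb R^N$, and suppose that $X=GP$ is known. Take $\sigma\in\{\pm1\}^N$ and write $\sigma-P\sigma=s\sqrt N\,v$, with $|v|=1$ and $0<s\le1$. Then

$$G\sigma=A+sY,\qquad A=GP\sigma+PG(1-P)\sigma,\qquad Y=\sqrt N(1-P)Gv. \tag{2}$$

The vector $A$ is a function of $X$. The vector $Y$ is independent of $X$, and we may write

$$Y=w-Pw+\xi v, \tag{3}$$

where $w\in\mathbb R^N$ and $\xi\in\mathbb R$ are independent standard Gaussians. This is the usual Gaussian conditioning [11].

### 2.2 The general case

Call a convex set $K$ *large* if $\gamma(K)\ge\exp(-x^{19}N^2)$. For upper bounds on rare events, knowing that $G\in K$ is like knowing $G$ on a small subspace.

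**Lemma 1.** *For every large $K$ there is a subspace $V=V(K)$, of dimension at most $x^{10}N$, with the following property. For every unit vector $v\perp V$ and every event $\mathcal A$ determined by $(X,Y)$,*

$$\gamma(\mathcal A,\ \|G\|\le4\mid K)\le e^{x^4N}\sup_X\gamma(\mathcal A\mid X).$$

*If $K$ is the whole space, then $V=\{0\}$.*

*Proof.* We construct $V$ by increments, as in regularity lemmas [12]. Let $I(V)$ be the relative entropy of the law of $X$ given $K$ with respect to its Gaussian law. Then $0\le I(V)\le-\ln\gamma(K)$. Put $\tau=x^9$. Starting from $\{0\}$, add a vector to $V$ whenever this increases $I$ by more than $\tau N$. The process stops within $x^{10}N$ steps.

Fix $v\perp V$. Dividing the component of $Y$ along $v$ by $\sqrt2$ gives a standard Gaussian vector $Z$ of dimension $m\le N$. When $\|G\|\le4$ we have $|Z|\le4\sqrt N$. Define

$$g(X,Z)=\frac{\gamma(K\mid X,Z)}{\gamma(K)},\qquad \bar g(X)=\mathbb E_Z\,g,\qquad g^*(X)=\sup_{|z|\le4\sqrt N}g(X,z).$$

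By Prékopa's theorem $g$ is log-concave. It suffices to prove $\mathbb E g^*\le e^{x^4N}$.

Let $D(X)$ be the relative entropy of the conditional density $f=g(X,\cdot)/\bar g(X)$. The stopping rule and the chain rule give $\mathbb E[\bar gD]\le\tau N$. Hence $\mathbb E[\bar g\,1_{D\le2\tau N}]\ge1/2$.

Take $X_0$ with $\bar g(X_0)>0$ and $D(X_0)\le2\tau N$. Talagrand's transport inequality [13] couples $z\sim f$ to a standard Gaussian with mean square distance at most $2D(X_0)$. Therefore

$$|\mathbb E_fz|\le2\sqrt{\tau N},\qquad \mathbb E_f|z|^2\ge m-4\sqrt\tau N.$$

Take any $X_1$ and any $|z_1|\le4\sqrt N$. Put $t=\sqrt\tau$ and $X_t=(1-t)X_0+tX_1$. In the integral defining $\bar g(X_t)$, substitute $Z=(1-t)z+tz_1$. Log-concavity gives

$$\bar g(X_t)\ge\bar g(X_0)^{1-t}g(X_1,z_1)^t\,(1-t)^m\,\mathbb E_f\!\left[f^{-t}e^{(|z|^2-|(1-t)z+tz_1|^2)/2}\right].$$

By Jensen's inequality, the logarithm of the product of the last two factors is at least

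$$-m(t+t^2)-2t\tau N+(t-t^2/2)(m-4\sqrt\tau N)-8t\sqrt\tau N-8t^2N\ \ge\ -23\tau N.$$

The terms $\pm mt$ have cancelled. Thus $\bar g(X_t)\ge e^{-23\tau N}\bar g(X_0)^{1-t}g^*(X_1)^t$.

The Prékopa–Leindler inequality [13] for the Gaussian law of $X$ integrates this pointwise bound to

$$1=\mathbb E\bar g\ge e^{-23\tau N}\,2^{-(1-t)}\,(\mathbb Eg^*)^t.$$

So $\mathbb Eg^*\le e^{24\sqrt\tau N}\le e^{x^4N}$. ∎

### 2.3 Some known facts

In (a) and (b), $\nu$ is a probability measure with a log-concave density relative to $\gamma$.

**(a) Concentration [13].** Sets at distance at least $y$ satisfy $\nu(A_1)\nu(A_2)\le e^{-Ny^2/8}$. For $y\ge x^3/3$ this is at most $e^{-6x^7N}$.

Consequently, among finitely many sets at mutual distance at least $x^3/3$, all but the heaviest have total mass at most $2e^{-3x^7N}$. Indeed, the sets can be divided into two groups that each carry at least half of that total.

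**(b) Resampling [14].** From $G$ form $\tilde G=G+tW$, with $W\sim\gamma$ independent. Then draw $G'$ from the posterior given $\tilde G$, with prior $\nu$. This chain is reversible for $\nu$.

A $k$-strongly log-concave measure and its tilt by $e^{b\cdot z}$ can be coupled at distance at most $|b|/k$ [15]. Using the same $W$, two copies of the chain can therefore be coupled so that each step divides their distance by at least $1+t^2$. Such a contraction bounds the spectral gap of a reversible chain [16, Prop. 30]. If $G,G''\sim\nu$ are independent, this gives

$$\mathbb E|f(G)-f(G'')|^2\le(1+t^{-2})\,\mathbb E|f(G)-f(G')|^2. \tag{4}$$

**(c) Grünbaum's inequality [17].** A real log-concave variable is at most its mean with probability at least $1/e$.

**(d) Sign patterns [18].** Put $\operatorname{sign}0=-1$. The vectors of a $k$-dimensional subspace have at most $\sum_{j\le k}\binom Nj$ sign patterns. For $k\le2x^{10}N$ this is at most $e^{x^9N}$.

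**(e) Submatrices.** Let $G_D$ be the principal submatrix on a set $D$ of sites. For $|D|=k$, the probability that $\|G_D\|>2\sqrt{k/N}+y$ is at most $2e^{-Ny^2/4}$ [19]. Let $\mathcal E$ be the event

$$\|G\|\le3,\qquad \|G_D\|\le10\sqrt{\delta\ell}\quad\text{whenever }\delta\ge x^3,\ |D|\le\delta N.$$

There are at most $e^{4k\ell}$ sets of each size $k\ge x^3N$. A union bound with $y=5\sqrt{k\ell/N}$ gives $\gamma(\mathcal E^c)\le e^{-x^4N}$.

## 3 The algorithms and their histories

The couplings $J_{ik}$ are the off-diagonal entries of $G$, and

$$H=-\sum_{i<k}J_{ik}\sigma_i\sigma_k,\qquad h_i=\sum_{k\ne i}J_{ik}\sigma_k .$$

Fix a threshold $\theta\ge0$ and call spin $i$ *unstable* if $\sigma_ih_i<-\theta$. This is the sign rule of [1] with a diagonal coupling $J_{ii}=\theta$, which only adds a constant to $H$. For comparison, the couplings $\pm N^{-1/2}$ simulated in [1] allow no nonzero field smaller than $N^{-1/2}$.

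The initial configuration is independent of $J$. We consider two algorithms, both of which stop when no spin is unstable.

* **The sequential algorithm.** The sites are visited in an order independent of $J$, each infinitely often, and a visited spin is flipped if it is unstable. This includes cyclic sweeps and Glauber dynamics in random order.
* **The greedy algorithm.** The unstable spin with the smallest $\sigma_ih_i$ is flipped. Here $\theta$ affects only the time at which the run stops.

For a configuration, let $F(x)$ be the fraction of sites with $|h_i|\le x$. Let $U(x)$ be the fraction with $\sigma_ih_i<-x$.

**Theorem.** *Let $M\ge N\ge3$, and suppose $x_1=(M\ln N/N^2)^{1/21}\le x_0$. Take either algorithm and any $\theta\ge0$. With probability at least $1-\exp(-x_1^{10}N)$, every configuration visited during the first $M$ flips satisfies*

$$F(x)\le C\left[x^2\ln(1/x)+U(x)\right],\qquad F(x)+U(x)\ge c\,\frac{x^2}{\ln^2(1/x)} \tag{5}$$

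*for all $x\in[x_1,x_0]$.*

**Corollary.** *Let $\theta\to0$ and $N\theta/\ln N\to\infty$, and put $M=\lceil2N/\theta\rceil$, so that $x_1\to0$. With probability tending to one, the final configuration satisfies (1) for all $x$ between $\max(\theta,x_1)$ and $x_0$.*

Indeed, when $\|G\|\le3$ the range of $H$ is at most $3N$. Each flip lowers $H$ by more than $2\theta$, so the run ends within $M$ flips. At the end $U(x)=0$ for $x\ge\theta$. For $\theta=N^{-1/2}$ we obtain (1) down to $x=N^{-1/43}$.

At $\theta=0$ the theorem gives (1) for the runs that end within $M=o(N^2/\ln N)$ flips. The measured number of flips is between order $N$ and $N^{1.1}$ [4,20], but we do not prove a bound on it.

We now fix the initial configuration and the order of visits. A *history* $a$ is a list of $k\le M$ sites. Its *cell* $K_a$ is the set of $G$ for which these are the first $k$ flips. A history has at most $N$ *children*, obtained by adding one site.

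A history determines all the configurations at which the algorithm has made its tests. Its cell is therefore defined by linear inequalities and is convex. Cells of equal length are disjoint, so

$$\sum_a\gamma(K_a)\le M+1. \tag{6}$$

There are at most $2N^M$ histories. We discard those with $\gamma(K_a)<N^{-2M}$, losing probability at most $2N^{-M}$. If $M\ln N\le x^{20}N^2$, all the remaining cells are large. We write $V_a=V(K_a)$.

## 4 The distribution of the local fields

Until Section 4.3 we fix $x$ with $M\ln N\le x^{20}N^2$. We also compute $F$ and $U$ using $\mu_i=\sigma_i(G\sigma)_i$ in place of $\sigma_ih_i$.

### 4.1 The upper bound

Put $B=100e^{16}$ and $\Delta(\sigma)=F(x)-F(7x)/100-B\,U(x)$. We show that $\Delta\le Cx^2\ell$ along the run.

*One site.* Consider a Gaussian variable with any mean and with standard deviation $s\ge x$. Let $p_-,p_0,p_+$ be the probabilities of $[-6x,-2x)$, $[-2x,2x]$ and $(2x,6x]$. Its density satisfies $f(y+4x)f(y-4x)\ge e^{-16}f(y)^2$. By the Cauchy–Schwarz inequality,

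$$p_0\le e^8\sqrt{p_+p_-}\le p_+/200+Bp_-/2.$$

Let $\psi$ take the values $-B$, $1$, $-1/100$ on these three intervals and vanish elsewhere. For $\beta=1/(2B)$ we get

$$\mathbb Ee^{\beta\psi}\le1+\tfrac43\beta\,(p_0-p_+/200-Bp_-/2)\le1. \tag{7}$$

*One configuration.* Fix a history $a$ and a configuration $\sigma$ at distance $s\sqrt N>x\sqrt N$ from $V_a$. Condition on $X$ and use (2) and (3). Except with probability $e^{-2N}$ we have $|Pw|\le3\sqrt N$. The ball of this radius in $V_a$ has an $x^2\sqrt N$-net with at most $e^{x^9N}$ points.

Replace $Pw$ by a fixed point of the net, and call the resulting stabilities $\mu_i'$. Given $\xi$, they are independent Gaussians with standard deviation $s$. By (7), $\sum_i\psi(\mu_i')\ge\Lambda N$ has probability at most $e^{-\beta\Lambda N}$.

For the net point nearest to $Pw$, at most $x^2N$ sites have $|\mu_i-\mu_i'|>x$. Hence $\sum_i\psi(\mu_i')\ge(\Delta-2Bx^2)N$ for that point. Lemma 1 now gives

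$$\gamma\big(\Delta(\sigma)\ge\Lambda+2Bx^2,\ \|G\|\le4\mid K_a\big)\le e^{x^4N}\big(e^{x^9N-\beta\Lambda N}+e^{-2N}\big). \tag{8}$$

*The whole run.* Attach a list of configurations to each history $a$. It contains the configuration reached by $a$, and all those within $x\sqrt N$ of $V_b$ for some child $b$. A configuration of the second kind differs from the sign of its projection on $V_b$ in at most $x^2N$ sites. By (d), the list has at most $e^{3x^2\ell N}$ members.

Let $\sigma$ be visited by the run. The empty history has $V=\{0\}$. So, on the way to $\sigma$, there is a last history $a$ for which $\sigma$ is farther than $x\sqrt N$ from $V_a$. By construction $\sigma$ is in the list of $a$.

It therefore suffices to sum (8) over the listed configurations to which it applies, and then over $a$ using (6). Take $\Lambda=5x^2\ell/\beta$. Apart from $\mathcal E^c$, the discarded cells and an event of probability $e^{-x^2N}$, every visited configuration satisfies

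$$F(x)\le F(7x)/100+B\,U(x)+Cx^2\ell. \tag{9}$$

### 4.2 The lower bound

A configuration with too few small fields can be followed continuously when the couplings change. We show that a large cell carries few such continuous families, and that the whole space carries none. We then follow the histories backward in time.

Let $d(\sigma,\sigma')$ be the fraction of sites where two configurations differ. Put

$$\phi=\frac{c_0x^2}{\ell^2},\qquad r=\frac{x^2}{2\cdot10^4\,\ell},\qquad\rho=x^3.$$

The constant $c_0$ is fixed in Lemma 4, and $x_0$ is chosen afterwards. In particular $x^3\le\phi\le r/36$.

The first lemma is an overlap gap estimate of the kind used in [8].

**Lemma 2.** *Suppose $\|\Gamma_D\|\le21\sqrt{r\ell}$ for all $|D|\le rN$. Suppose also that $|(\Gamma(\sigma-\sigma'))_i|\ge x/2$ on all but $6\phi N$ of the sites where $\sigma$ and $\sigma'$ differ. Then*

$$d(\sigma,\sigma')\le12\phi\qquad\text{or}\qquad d(\sigma,\sigma')>r. \tag{10}$$

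*Proof.* Otherwise the set $D$ of these sites gives $|D|x^2/8\le|\Gamma_D(\sigma-\sigma')|^2\le441\,r\ell\cdot4|D|$. This contradicts the value of $r$. ∎

Call $\sigma$ *gapped* for $G$ if $G$ is within $\rho$ of $\mathcal E$ and at most $2\phi N$ sites have $\mu_i\le x/2$.

Moving $G$ by at most $\rho$ changes at most $4x^4N\le\phi N$ fields of any configuration by more than $x/2$. Lemma 2 with $\Gamma=G$ therefore gives (10) whenever $\sigma$ and $\sigma'$ are gapped for two matrices at distance at most $\rho$.

A *branch* on a set $\Omega$ of matrices is a measurable choice of a gapped $\sigma(G)$ such that $d(\sigma(G),\sigma(G'))\le12\phi$ whenever $G,G'\in\Omega$ are at distance at most $\rho$.

Let $\mathcal B$ be the set of $G\in\mathcal E$, outside the discarded cells, for which some visited configuration has at most $\phi N$ sites with $\mu_i\le x$. Let $\sigma_G$ be the first such configuration. We must show that $\gamma(\mathcal B)$ is small. Call $S\subset\mathcal B$ *coherent* if $G\mapsto\sigma_G$ is a branch on $S$.

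In the next three lemmas, $K$ is convex and $\nu=\gamma(\cdot\mid K)$.

**Lemma 3.** *Let $S\subset K$ be coherent, with $\nu(S)\ge e^{-4x^8N}$. There is a branch on a set $\Omega\subset K$, with $\nu(\Omega)\ge1-e^{-x^7N}$, such that $d(\sigma(G),\sigma_G)\le12\phi$ on $S\cap\Omega$.*

*Proof.* Let $\Omega_1$ consist of the points of $K$ at distance less than $\rho/3$ from $S$. By (a), $\nu(\Omega_1^c)\le e^{-5x^7N}$. For $G\in\Omega_1$, take the first $G_0$ in a countable dense subset of $S$ at distance less than $\rho/3$, and put $\sigma(G)=\sigma_{G_0}$.

This configuration is gapped and has the stated agreement on $S$. It has the continuity of a branch, but only up to distance $\rho/3$. We restore the radius $\rho$ as follows.

Run the chain (b) with $t=1/N$ for $3N^2$ steps. Call a path *safe* if it stays in $\Omega_1$ and all its steps have length at most $\rho/3$. At stationarity a step equals $t(W-W')$, where $W$ and $W'$ both have law $\gamma$. Its length is thus at most $6/\sqrt N$, except with probability $4e^{-N/4}$. So a stationary path is unsafe with probability at most $e^{-2x^7N}$.

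Let $\Omega$ be the set of starting points from which the path is safe with probability at least $2/3$. It has the required mass by Markov's inequality.

Take $G,G'\in\Omega$ at distance at most $\rho$, and couple their paths as in (b). With positive probability both paths are safe. Their distance never exceeds $\rho$, so (10) holds for the two configurations at every time. At the end the distance is below $\rho/3$, so the first alternative holds there.

One step changes $d$ by at most $24\phi$, which is too little to pass between the alternatives. Hence the first alternative also holds at time zero. ∎

For large $K$, put $\hat V(K)=V(K)+(\mathbb E_\nu G)V(K)$. This subspace has dimension at most $2x^{10}N$.

**Lemma 4.** *Let $K$ be large. Let $p\in\mathbb R^N$ be such that each coordinate of $Gp$ varies by at most $x^3$ on $K$. Take a branch on $\Omega\subset K$, with $\nu(\Omega)\ge1-x^5$, satisfying $|\sigma(G)-p|^2\le4\delta N$ for some $\delta\in[r/2,1]$. Then there is $u\in\hat V(K)$ such that*

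$$\#\{i:\sigma_i(G)u_i\le0\}\le\delta N/2$$

*on $\Omega$, apart from a set of mass at most $e^{-x^7N}$.*

*Proof.* We first show that the branch is nearly constant. Use one step of (b) with $t=x/(200\sqrt{\delta\ell})\le1$. Call $(G,W)$ *typical* if $G\in\Omega$, $W\in\mathcal E$, and all but $\phi N$ coordinates of $tW(\sigma(G)-p)$ have modulus at most $x/8$.

Given $G$, each of these coordinates is Gaussian with variance at most $8t^2\delta=x^2/(5000\ell)$. Its modulus exceeds $x/8$ with probability less than $x^{10}$. Thus the pair is typical with probability at least $1-3x^5$.

For two typical pairs with the same $\tilde G$ we have

$$\tilde G(\sigma-\sigma')=G\sigma-G'\sigma'+tW(\sigma-p)-tW'(\sigma'-p)+(G'-G)p.$$

So Lemma 2 applies with $\Gamma=\tilde G$. Given $\tilde G$, the relation $d\le12\phi$ therefore divides the typical matrices into classes. Different classes are at distance at least $\rho$, by the definition of a branch.

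By (a), applied to the posterior, all the classes but one have total mass at most $2e^{-3x^7N}$. Extending $\sigma$ arbitrarily outside $\Omega$, we obtain $\mathbb E\,d(\sigma(G),\sigma(G'))\le13\phi$.

By (4), some fixed $q\in\{\pm1\}^N$ has $\mathbb E\,d(\sigma(G),q)\le26\phi/t^2$. The part of $\Omega$ where $d(\sigma(G),q)\le100\phi/t^2$ has mass at least $1/2$. Enlarge it by $\rho$ and use (a). Apart from mass $e^{-x^7N}$, on $\Omega$ we have

$$d(\sigma(G),q)\le\delta_1:=112\phi/t^2=Cc_0\delta/\ell. \tag{11}$$

We now find $u\in\hat V(K)$ such that

$$\#\{i:q_iu_i\le0\}\le C\delta_1\ell N. \tag{12}$$

Let $s\sqrt N$ be the distance of $q$ from $V(K)$. If $s^2\le2000\,\delta_1\ell$, take $u=Pq$.

Suppose instead that $s^2>2000\,\delta_1\ell$. Where (11) holds, at most $\delta_1N$ coordinates of $G(\sigma(G)-q)$ exceed $s$ in modulus. Otherwise the submatrix bound, with constant 11 on at most $3\delta_1N$ sites, would give $s^2\le1452\,\delta_1\ell$. Since $\sigma(G)$ is gapped,

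$$\#\{i:q_i(Gq)_i<-s\}\le4\delta_1N \tag{13}$$

on a subset of $\Omega$ of mass at least $1-2x^5$.

Write $Gq=A+sY$ as in (2), and let $n$ count the sites with $q_iA_i\le0$. Such a site is counted in (13) if $q_iw_i<-2$ and $|(\xi v-Pw)_i|\le1$.

Condition on $X$ under $\gamma$, and suppose $n\ge C_1\delta_1N$. Except with probability $2e^{-cn}$, at least $n/60$ of these sites have $q_iw_i<-2$, and $|\xi v-Pw|^2\le n/200$. The second estimate holds because this variable is $\chi^2$ with at most $x^{10}N+1$ degrees of freedom. For large $C_1$, (13) then has conditional probability at most $e^{-\phi N}$.

By Lemma 1, $\mathbb E_\nu n\le(C_1\delta_1+2x^5+e^{(x^4-\phi)N})N\le C\delta_1N$. Take $u=\mathbb E_\nu A$, which lies in $\hat V(K)$. Each $A_i$ is linear in $G$, so it is log-concave under $\nu$. By (c), $q_iu_i\le0$ implies $\nu(q_iA_i\le0)\ge1/e$. This proves (12).

Together, (11) and (12) bound the number of sites with $\sigma_i(G)u_i\le0$ by $Cc_0\delta N$, where $C$ does not depend on $c_0$. Choose $c_0\le1/(2C)$. ∎

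For the whole space we have $\hat V=\{0\}$. Lemma 4 with $p=0$ and $\delta=1$ would give $N\le N/2$. Hence *the whole space carries no branch of mass at least $1-x^5$.*

Consider two branches of mass at least $1-e^{-x^7N}$. On their common domain they satisfy (10). The sets where the two alternatives hold are at distance at least $\rho$, so one of them has mass at most $e^{-3x^7N}$. Call the branches *distinct* if this is true of the set where $d\le12\phi$.

**Lemma 5.** *Let $\gamma(K)\ge N^{-2M}$. Then $K$ carries at most $e^{x^8N}$ pairwise distinct branches of mass at least $1-e^{-x^7N}$.*

*Proof.* It suffices to consider a family of $n\le e^{2x^8N}$ branches. Let $\Omega$ be the set where all are defined and all pairs have $d>r$. Its complement has mass $\omega\le2n^2e^{-x^7N}$. Start with $p=0$ and $\delta=1$, and repeat the following round while $\delta\ge r/2$.

Divide $K$ into convex pieces according to the cube of a grid of side $x^3$ that contains $Gp$. At most $e^{C\ell N}$ pieces meet $\Omega$, since $|Gp|\le4\sqrt N$ there. By Markov's inequality, some piece has relative mass at least $e^{-C\ell N}$ and gives conditional mass at most $4\omega$ to $\Omega^c$. Replace $K$ by this piece.

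Apply Lemma 4 to every branch. By (d), a fraction at least $e^{-x^9N}$ of them give the same $\operatorname{sign}u$. Keep these, take this sign vector as the new $p$, and halve $\delta$. Removing the exceptional sets of Lemma 4 leaves a new value of $\omega$ at most $4\omega+ne^{-x^7N}$.

There are at most $C\ell$ rounds. Throughout them $\omega\le x^5$ and $\gamma(K)\ge N^{-2M}e^{-C\ell^2N}$, so $K$ stays large and Lemma 4 applies.

At the end all the remaining branches have $d(\sigma(G),p)<r/2$, so only one remains. Thus $n\le e^{C\ell x^9N}\le e^{x^8N}$. ∎

*Following the histories backward.* Let $\mathcal B_a$ be the part of $\mathcal B\cap K_a$ on which $\sigma_G$ is reached at $a$ or later. Starting from the longest histories, we cover $\mathcal B_a$ by at most $e^{x^8N}$ coherent sets, apart from losses made at $a$ and at its descendants.

The part on which $\sigma_G$ is reached exactly at $a$ is coherent, because $\sigma_G$ is constant there. Together with the sets inherited from the children, this gives at most $e^{2x^8N}$ coherent sets.

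Drop those whose mass relative to $K_a$ is below $e^{-4x^8N}$, and extend the others by Lemma 3. From the resulting branches select a maximal pairwise distinct family. By Lemma 5 it has at most $e^{x^8N}$ members. For each selected branch, with domain $\Omega$, take the set

$$\{G\in\mathcal B_a\cap\Omega:\ d(\sigma_G,\sigma(G))\le r\}.$$

By (10), on this set $d(\sigma_G,\sigma(G))\le12\phi$. Two of its points at distance at most $\rho$ then have $d(\sigma_G,\sigma_{G'})\le36\phi\le r$. Using (10) again, the set is coherent.

By maximality, these new sets cover each extended set apart from relative mass $3e^{-x^7N}$. The loss at $a$ is therefore at most $e^{-2x^8N}\gamma(K_a)$.

The empty history carries no branch of the required mass, so all its sets are dropped. By (6),

$$\gamma(\mathcal B)\le(M+1)e^{-2x^8N}\le e^{-x^8N}. \tag{14}$$

### 4.3 Proof of the theorem

We have $\mu_i=\sigma_ih_i+G_{ii}$. Except with probability $2Ne^{-Nx_1^2/16}$, all $|G_{ii}|$ are at most $x_1/2$. Every $y\ge x_1/2$ satisfies $M\ln N\le y^{20}N^2$.

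Apply (9) at the scales $y=2x_17^k\le x_0$ and iterate upward. Since $U$ is decreasing, $F\le1$ and $49/100<1$, at each of these scales $F(y)\le C[y^2\ln(1/y)+U(y)]$. Taking the first scale $y\ge2x$ gives the first inequality of (5) for the fields $h_i$, after reducing $x_0$ by a constant factor.

Apply (14) at the scales $y=x_12^{k-1}\le x_0$. Taking the last scale $y\le x/2$ gives the second inequality.

There are $O(\ln N)$ scales, and the probabilities of all the excluded events sum to less than $\exp(-x_1^{10}N)$. ∎

## 5 Conclusions

Under the hypotheses of Section 3, the exponent found in [1] is exact for both algorithms. Their final configurations differ from those of any ensemble of stable states with $P(0)>0$, whatever its energy. They also differ from states whose density vanishes with a higher power of $h$.

The proof applies to any rule with convex cells, at most $N$ choices per flip and $o(N^2/\ln N)$ flips. This explains why the order of the updates does not affect the exponent.

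The theorem also bears on the question, raised at the end of [1], of how the small fields are related to the relaxation. Consider random updates at rate one per site, and let $u$ be the fraction of sites with $\sigma_ih_i<0$. By (5), $u\le Cx^2\ln(1/x)+(C+1)U(x)$. Choose $x$ so that the first term is $u/2$. As long as $x\in[\max(\theta,x_1),x_0]$, the energy density decreases at a mean rate of at least

$$2xU(x)\ge c\,u^{3/2}/\sqrt{\ln(1/u)}.$$

Since the energy density is bounded, an asymptotic law $u\sim t^{-a}$ requires $a\ge2/3$.

Several questions remain open. We control the integrated distribution rather than the density, and we have not removed the logarithms. At $\theta=0$ a bound $o(N^2/\ln N)$ on the number of flips is still needed. The proof does not cover couplings $\pm N^{-1/2}$, nor the reluctant algorithm, whose cells are not convex. It also does not decide the weak breaking of replica symmetry proposed in [1].
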